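\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Al}{\mathbb{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Lim}{\mathcal{L}}
\newcommand{\dom}{\mathit{dom}}
\newcommand{\name}{\mathit{name}}

\title{Invariant determinantal processes are Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that for every countably infinite group $G$, the determinantal process of any equivariant positive contraction of $\ell^2(G)$ is isomorphic to a Bernoulli shift. This extends results of Lyons and Steif for $\mathbb{Z}^d$ and of Lyons and Thom for amenable groups. The proof goes through a sufficient condition for being Bernoulli that is valid over all countably infinite groups. It follows that the free uniform spanning forest of any Cayley graph is Bernoulli, and that over a sofic group the non-trivial determinantal processes have completely positive entropy and are classified by sofic entropy.
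\end{abstract}
\maketitle

\section{Introduction}

A large part of classical entropy theory is now available for non-amenable groups. Bowen's \emph{sofic entropy} \cite{Bowen} and Seward's isomorphism theorem \cite{SewardIso} classify the Bernoulli shifts of a sofic group. Positive entropy has many of the expected consequences. Meyerovitch \cite{Mey} showed that it forces finite stabilizers on a set of positive measure, and deduced freeness for faithful actions of completely positive entropy. Hayes \cite{Hayes} showed that such actions are mixing, and Seward \cite{SewardSinai} extended Sinai's factor theorem.

These results say that an action with enough entropy resembles a Bernoulli shift. For amenable groups, Ornstein theory \cite{OW} goes further and shows that many natural processes \emph{are} Bernoulli shifts. That theory rests on the Rokhlin lemma, and it breaks down in general: by Popa's work \cite{Popa}, a factor of a Bernoulli shift need not be Bernoulli. Processes over non-amenable groups have mostly been recognized as Bernoulli by co-induction or by explicit algebraic codings, as in \cite{LindSchmidt,MRV}.

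A natural test case is provided by \emph{determinantal processes}. Throughout, $G$ is a countably infinite group acting on a set $V$ with finitely many orbits and finite stabilizers. A positive contraction $Q$ of $\ell^2(V)$ defines a probability measure $\mu_Q$ on $\{0,1\}^V$ by
$$\mu_Q(\{x ~:~ x(v)=1 \ \forall v \in F\}) = \det\left(Q(u,v)\right)_{u,v \in F}$$
for finite $F \subset V$. It is invariant if $Q$ commutes with $G$. We prove the following:

\begin{theorem}\label{thm:det}
Let $Q$ be a positive contraction of $\ell^2(V)$ that commutes with $G$. If the action $G \curvearrowright (\{0,1\}^V,\mu_Q)$ is faithful, then it is isomorphic to a Bernoulli shift $G \curvearrowright (K^G,\kappa^G)$. In particular, when $V=G$ this holds for every such $Q \ne 0,I$.
\end{theorem}

The case $G=\mathbb{Z}^d$ is due to Lyons and Steif \cite{LyonsSteif}, and the amenable case to Lyons and Thom \cite{LyonsThom}. For sofic groups, Lyons and Thom showed that $\mu_Q$ is a $\bar d$-limit of finitely dependent processes, and asked whether it is a factor of a Bernoulli shift. M\'esz\'aros \cite{Meszaros} computed its sofic entropy. The factor property is the easy part of our argument (Lemma \ref{lem:strong}). It is in the spirit of Nam, Sly and Zhang \cite{NSZ}, and we claim no priority for it. The content of Theorem \ref{thm:det} is the isomorphism.

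We deduce Theorem \ref{thm:det} from a general criterion. Roughly, a measure is \emph{Lipschitz predictable} if changing a small density of observed values has a proportionally small average effect on the prediction of the others, and conditioning does not create a tail (see Definition \ref{def:LP}).

\begin{theorem}\label{thm:main}
Let $\mu$ be a Lipschitz predictable invariant measure on $\{0,1\}^V$. If the action $G \curvearrowright (\{0,1\}^V,\mu)$ is faithful, then it is isomorphic to a Bernoulli shift.
\end{theorem}

In Section \ref{sec:round} we reveal the process in a random order and convert the new information into i.i.d.\ letters. This gives an isomorphism after taking the product with an auxiliary noise. The remaining difficulty is to cancel the noise. In Section \ref{sec:noise} we show that an imitation of it can be computed from the process itself, while reading only a small density of sites. A back-and-forth argument in Section \ref{sec:proof} completes the proof.

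Several ingredients are borrowed. Random orders in entropy theory go back to Kieffer \cite{Kieffer}, and orderings of orbits are central in \cite{SewardSinai}. Building isomorphisms by perturbing joinings is the method of Burton and Rothstein \cite{BR}. Lemma \ref{lem:compress} combines Wyner's random codebooks \cite{Wyner} with the interval algorithm of Han and Hoshi \cite{HanHoshi}. Section \ref{sec:noise} uses the random relabeling of Ab\'ert and Weiss \cite{AW}, and the idea of Benjamini, Schramm and Wilson \cite{BSW} that coalescing paths can be followed while reading few bits.

\section{Notation and definitions}

\subsection{Processes}

We write $e$ for the identity of $G$, $H$ for Shannon entropy, $\CC=\{0,1\}^{\mathbb{N}}$ for the Cantor set, and $F \Subset V$ when $F$ is a finite subset of $V$. For $p \in [0,1]$ put $p[1]=p$ and $p[0]=1-p$.

A \textbf{process} is a random family $Z=(Z_g)_{g \in G}$ with values in a compact metric space, whose law is invariant under left translations. Processes that appear together are jointly invariant. A \textbf{factor} of $Z$ is an equivariant measurable function of $Z$. Fix representatives $v_1,\ldots,v_r$ for the orbits in $V$. We let $X$ be a sample of $\mu$, and view it as a process by setting $X_g=(X(gv_j))_{j \le r}$. Other invariant random functions on $V$ are viewed as processes in the same way.

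A finite-valued random variable is \textbf{$\epsilon$-determined} by $Z$ if it equals a function of $Z$ with probability greater than $1-\epsilon$. We write $\Rightarrow$ for convergence in law. The following facts are proved by approximating measurable functions by almost surely continuous ones:
\begin{itemize}
\item[(F1)] If $Z_n \Rightarrow Z$ and $\kappa$ is a finite-valued factor of $Z$, there are factors $\kappa_n$ of $Z_n$ with $(Z_n,\kappa_n) \Rightarrow (Z,\kappa)$. This convergence is joint with any variables that converge jointly with $Z_n$.
\item[(F2)] If $(Z_n,Y) \Rightarrow (Z,Y)$, where the law of $Y$ does not depend on $n$, then $(Z_n,\psi(Y)) \Rightarrow (Z,\psi(Y))$ for every measurable map $\psi$ into a compact metric space.
\end{itemize}

\subsection{Lipschitz predictable measures}

A \textbf{pattern} is an element $\omega \in \{0,1,*\}^V$. Its domain is $\dom(\omega)=\{v : \omega(v) \ne *\}$. For $F \Subset V$, let $\omega|_F$ also denote the event that $x$ agrees with $\omega$ on $F \cap \dom(\omega)$. The pattern is \textbf{feasible} if all these events have positive $\mu$-measure. In that case $\Lim(\omega)$ denotes the set of weak-$*$ cluster points of the net $\left(\mu(\cdot \mid \omega|_F)\right)_{F \Subset V}$.

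\begin{defn}\label{def:LP}
An invariant measure $\mu$ is \textbf{Lipschitz predictable} if there are an equivariant Borel map $\Phi:\{0,1,*\}^V \to [0,1]^V$ and a constant $C$ so that:
\begin{itemize}
\item[(P1)] Every invariant random feasible pattern $\omega$ almost surely satisfies
$$\lim_{F \Subset V} \mu(x(v)=1 \mid \omega|_F) = \Phi_v(\omega) \quad \forall v \in V.$$
\item[(P2)] Every two jointly invariant random patterns $\omega,\omega'$ satisfy
$$\max_{v} \EE|\Phi_v(\omega)-\Phi_v(\omega')| \le C \max_v \PP(\omega(v) \ne \omega'(v)).$$
\item[(P3)] For every feasible $\omega$, each measure in $\Lim(\omega)$ has trivial tail.
\end{itemize}
\end{defn}

Until the end of Section \ref{sec:proof}, $\mu$ is as in Theorem \ref{thm:main}. By (P3) for the empty pattern, $\mu$ has trivial tail, so it is mixing.

\subsection{Explorations}

A \textbf{noise} is an i.i.d.\ process $U$ with non-atomic marginal that is independent of $X$. An \textbf{exploration} consists of a noise $U$ and patterns $\omega^0,\ldots,\omega^k$ produced as follows. The pattern $\omega^0$ is empty. In the $j$'th \textbf{round} we specify a site $v$ and a set $D \subset G$ that is a factor of $(U,\omega^{j-1})$. We then obtain $\omega^j$ from $\omega^{j-1}$ by writing $X(gv)$ at $gv$ for all $g \in D$.

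The \textbf{transcript} is $Y=(U,\omega)$, where $\omega=\omega^k$. It determines all the $\omega^j$, and it is free and ergodic. To \textbf{add noise} is to replace $U$ by $(U,U')$, where $U'$ is i.i.d.\ and independent of $(U,X)$. In the next two lemmas the sets $D$ may also be non-equivariant measurable functions of $(U,\omega^{j-1})$.

\begin{lemma}\label{lem:markov}
Let $Y=(U,\omega)$ be a transcript.
\begin{enumerate}
\item[(a)] The conditional law of $X$ given $Y$ is almost surely in $\Lim(\omega)$.
\item[(b)] For $F \Subset V$, the conditional law of $X$ given $(Y,X|_{V \setminus F})$ is $\mu(\cdot \mid X|_{V \setminus T})$, evaluated at $T=F \setminus \dom(\omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose the conditional law before a round is $m \in \Lim(\omega)$, and the round reveals $R \subset V$. For $R' \Subset R$, the measure $m(\cdot \mid X|_{R'})$ is a cluster point of the net $\mu(\cdot \mid \omega|_F, X|_{R'})$. As $R'$ increases to $R$ it converges to $m(\cdot \mid X|_R)$. The claim follows by a diagonal argument and induction.

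(b) Fix $T \subset F$, and run the exploration with $X|_T$ replaced by zeros. If either run avoids $T$, the two runs coincide. So the event $F \setminus \dom(\omega)=T$, and the value of $Y$ on this event, are functions of $(U,X|_{V \setminus T})$. Conversely, on this event $(Y,X|_{V\setminus F})$ determines $(U,X|_{V \setminus T})$.
\end{proof}

\begin{lemma}\label{lem:continuity}
Let $Y_n=(U_n,\omega_n)$ be transcripts, and let $Z_n$ be functions of $Y_n$ with values in a fixed compact metric space.
\begin{enumerate}
\item[(a)] Suppose $Z_n \Rightarrow Z$ and $\PP(v \in \dom(\omega_n)) \to 0$ for all $v$. Then $(Z_n,X) \Rightarrow (Z,X)$ with $Z$ independent of $X$.
\item[(b)] Suppose $(Z_n,\omega_n,X) \Rightarrow (Z,\omega,X)$, where $Y=(U,\omega)$ is a transcript and $\sigma(Z)=\sigma(Y)$. Then $\PP(X(v)=1 \mid Y_n) \Rightarrow \PP(X(v)=1 \mid Y)$, jointly with any variables that converge jointly with $Z_n$.
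\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $f$ be continuous. By Lemma \ref{lem:markov}(b), $\EE(f(X) \mid Y_n,X|_{V \setminus F})$ equals $\mu(f \mid X|_{V \setminus F})$ with probability tending to one. For large $F$ this is close to $\mu(f)$ in $L^1$.

(b) Put $\phi_F(\omega,X)=\mu(x(v)=1 \mid X|_{V \setminus T})$, where $T=F \setminus \dom(\omega)$. By Lemma \ref{lem:markov}, (P3) and reverse martingale convergence, $\phi_F(\omega,X) \to \PP(X(v)=1 \mid Y)$ in $L^1$ as $F$ increases to $V$. Choose $F$ and a continuous $f$ so that $f(Z)$ is within $\epsilon$ in $L^1$ of both $\phi_F(\omega,X)$ and this limit. By (F2), $\EE|\phi_F(\omega_n,X)-f(Z_n)|<\epsilon$ for large $n$. Conditioning on $Y_n$ gives $\EE|\PP(X(v)=1 \mid Y_n)-f(Z_n)|<\epsilon$.
\end{proof}

\section{Coding a single round}\label{sec:round}

In this section we fix a transcript $Y=(U,\omega)$ and one further round $(v,D)$. Put $x_g=1_D(g)X(gv)$. We will show that, after adding noise, $(Y,x)$ is isomorphic over $Y$ to the product of $Y$ with a Bernoulli shift. We will also show that the isomorphism is stable under perturbations of $Y$.

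\subsection{Codes}

A \textbf{schedule} is a bounded factor $(s_g)$ of $Y$ with values in $\{0,1,2,\ldots\}$. Let $(\tau_g)$ be i.i.d.\ uniform on $[0,1]$ and independent of $(Y,X)$. We reveal $x_g$ at time $t_g=s_g+\tau_g$. Let $\FF_t$ be generated by $Y$, $\tau$ and the values revealed strictly before $t$, and let $\omega_t$ be the corresponding pattern. Then almost surely
\begin{equation}\label{eq:p}
p_g := \PP(x_g=1 \mid \FF_{t_g}) = 1_D(g)\,\Phi_{gv}(\omega_{t_g}).
\end{equation}
Indeed, (P1) applies to $\omega_t$ for each fixed $t$, and $\omega_t$ does not depend on $\tau_g$ as long as $t_g \ge t$. By Fubini's theorem the conclusion of (P1) holds for $\omega_{t_g}$, and we apply Lemma \ref{lem:markov}(a).

The function
$$h(t)=\EE\left(-\log p_e[x_e]\,;\, t_e<t\right)$$
is continuous and non-decreasing, with $h(0)=0$. We call $h=h(\infty)$ the \textbf{capacity}.

To \textbf{refine} the schedule is to add the first $j$ binary digits of $\tau$ to the noise, and to replace $s_g,\tau_g$ by the integer and fractional parts of $2^jt_g$. This changes neither the order of the times nor the numbers $p_g$.

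A \textbf{list} in $b \Subset G$ is a sequence $\lambda=((g_1,p_1,x_1),\ldots,(g_k,p_k,x_k))$ with distinct $g_i \in b$, $p_i \in [0,1]$ and $x_i \in \{0,1\}$.

\begin{defn}
A \textbf{code} over $Y$ consists of the following:
\begin{itemize}
\item A schedule, and a partition of $G$ into finite \textbf{blocks} that is a factor of $Y$.
\item A fully supported probability vector $\alpha$ on a finite set $\Al$.
\item For each block $b$, a \textbf{rule} that depends measurably and equivariantly on $Y$. It assigns to each list $\lambda$ in $b$ a probability vector $\pi_b(\lambda)$ on $\Al^b$, so that $\pi_b(\emptyset)=\alpha^b$ and
\begin{equation}\label{eq:split}
\pi_b(\lambda)=p\,\pi_b(\lambda,(g,p,1))+(1-p)\,\pi_b(\lambda,(g,p,0)).
\end{equation}
\end{itemize}
Let $\pi_{b,t}$ be the value of the rule on the list of all $(g,p_g,x_g)$ with $g \in b$ and $t_g<t$, in order of time. The \textbf{output} is the process $A$ for which, given $(Y,\tau,X)$, the words $A|_b$ are independent with laws $\pi_{b,\infty}$.
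\end{defn}

It is enough to define a rule on \emph{possible} lists, those with all $p_i[x_i]>0$. From the first impossible entry on, we keep the vector unchanged.

\begin{lemma}\label{lem:bayes}
Given $\FF_t$, the words $A|_b$ are independent with laws $\pi_{b,t}$. In particular, $A$ has law $\alpha^G$ and is independent of $(Y,\tau)$. If $g \in b$ and $\lambda$ is the list of $b$ before time $t_g$, then
\begin{equation}\label{eq:q}
q_g:=\PP(x_g=1 \mid \FF_{t_g},A)=p_g\,\frac{\pi_b(\lambda,(g,p_g,1))(A|_b)}{\pi_b(\lambda)(A|_b)}.
\end{equation}
\end{lemma}
\begin{proof}
Condition on $(Y,\tau)$, and fix words $a_b$ for finitely many blocks. The product $\prod_b \pi_{b,t}(a_b)$ changes at finitely many times, one factor at a time. By \eqref{eq:split} it is a martingale. This proves the first claim. Bayes' formula, applied just before and just after $t_g$, gives \eqref{eq:q}.
\end{proof}

A code is \textbf{regular} if two conditions hold. First, there is a finite-valued factor $\kappa$ of $Y$ so that $\kappa_g$ determines $s_g$ and the translates by $g^{-1}$ of the block of $g$ and of its rule. Second, these finitely many rules are Lipschitz in the variables $p_i$, and their entries are bounded away from zero.

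\begin{lemma}\label{lem:regular}
For every code and $\epsilon>0$ there is a regular code with the same schedule and the same $\alpha$, so that the two outputs can be coupled over $(Y,\tau,X)$ to differ at each $g$ with probability less than $\epsilon$.
\end{lemma}
\begin{proof}
Keep the blocks of finitely many shapes that cover most of $G$, and break the others into singletons with the constant rule. Mix each rule with a small multiple of $\alpha^b$, so that all entries are at least $3\gamma$ for some $\gamma>0$. By \eqref{eq:split},
$$\pi_b(\lambda,(g,p,x))=\pi_b(\lambda)+(x-p)\Delta,$$
where $\Delta=\Delta(Y,\lambda,g,p)$ is a bounded vector with sum zero. Use $U$ to choose a root in each block. Approximate $\Delta$ in probability, under the law of the actual lists, by a vector $\Delta'$ with sum zero that is Lipschitz in the real variables and depends on $Y$, seen from the root, through a finite partition. Define $\pi_b'(\emptyset)=\alpha^b$ and
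$$\pi'_b(\lambda,(g,p,x))=\pi'_b(\lambda)+\chi(m)(x-p)\Delta'.$$
Here $m$ is the least entry of the two vectors $\pi_b'(\lambda)+(y-p)\Delta'$, $y \in \{0,1\}$. The function $\chi:\mathbb{R} \to [0,1]$ is Lipschitz, equal to $0$ below $\gamma$ and to $1$ above $2\gamma$. This is a regular code, with entries at least $\gamma$. By induction on the length of the list, $\pi'_{b,\infty} \to \pi_{b,\infty}$ in probability as $\Delta' \to \Delta$.
\end{proof}

\begin{lemma}\label{lem:strong}
Let $A$ be the output of a regular code. Given $(Y,\tau,X,A)$, let the $\xi_g$ be independent, uniform on $[0,q_g]$ if $x_g=1$ and on $[q_g,1]$ otherwise. Then $\xi$ is i.i.d.\ uniform and independent of $(Y,\tau,A)$, and $x$ is a factor of $(Y,\tau,A,\xi)$.
\end{lemma}
\begin{proof}
By \eqref{eq:q}, $\xi_g$ is uniform given $\FF_{t_g}$, $A$ and all earlier values of $\xi$. Ordering any finite subset of $G$ by time gives the first claim.

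We have $x_g=1_{[\xi_g \le q_g]}$, and we solve this equation by iteration. Put $x^0=0$. Given $x^n$, let $\omega^n_t$ be obtained from $\omega$ by writing $x^n_g$ at $gv$, if it is still blank, for $g \in D$ with $t_g<t$, in order of time. Define $p^n_g$ and $q^n_g$ by the right hand sides of \eqref{eq:p} and \eqref{eq:q}, using $\omega^n$, $p^n$ and $x^n$. Put $x^{n+1}_g=1_{[\xi_g \le q^n_g]}$. Each $x^n$ is a factor of $(Y,\tau,A,\xi)$. Let
$$d_n(t)=\PP(x^n_e \ne x_e,\ t_e<t), \qquad u_n(t)=\EE\left(|p^n_e-p_e|\,;\,t_e<t\right).$$

By Lemma \ref{lem:bayes}, the law given $(Y,\tau)$ of $A$ and of the pairs $(x_g,\xi_g)$ with $t_g<t$ depends on $\tau$ only through $(\min\{t_g,t\})_{g}$. Let $f(t) \ge 0$ be a function of these data and of $Y$. Integrating over $\tau_e$, we get for an integer $k$ and $k \le t<k+1$:
\begin{equation}\label{eq:hazard}
\EE\left(f(t_e)\,;\,k \le t_e<t\right) \le \int_k^t \frac{\EE f(y)}{k+1-y}\,dy.
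\end{equation}

Below, $C$ denotes constants that do not depend on $n$. By (P2), $\EE|\Phi_v(\omega^n_t)-\Phi_v(\omega_t)| \le C d_n(t)$. Given $A$ and the past at time $t_e$, the probability that $x_e^{n+1} \ne x_e$ is $|q^n_e-q_e|$. By regularity there is $K \Subset G$ so that
$$|q^n_e-q_e| \le C|p^n_e-p_e|+C\sum_{g \in K,\ t_g<t_e}\left(|p^n_g-p_g|+|x^n_g-x_g|\right).$$
So \eqref{eq:hazard} bounds both $u_n(t)-u_n(k)$ and $d_{n+1}(t)-d_{n+1}(k)$ by
$$C\int_k^t \frac{d_n(y)+u_n(y)}{k+1-y}\,dy.$$
The function $z=\limsup_n d_n+\limsup_n u_n$ is Lipschitz and $z(0)=0$. It satisfies $z(t) \le z(k)+C\int_k^t z(y)(k+1-y)^{-1}dy$. By Gronwall's inequality and induction on $k$ it vanishes identically. Thus $x^n_e \to x_e$ in probability.
\end{proof}

\subsection{Compression}

The next lemma is the main step. It replaces $\xi$ by a function of the output, and at the same time makes the output almost a function of $x$.

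\begin{lemma}\label{lem:compress}
Let $A$ be the output of a regular code with $H(\alpha)<h$, and let $\epsilon>0$. There are a transcript $Y^+$, obtained from $Y$ by adding noise, and a regular code over $Y^+$ of capacity $h$, with letter distribution $\beta=\alpha \times \alpha'$ and $H(\beta)<h$, whose output $\hat A$ has the following properties:
\begin{enumerate}
\item[(I)] The first component of $\hat A$ can be coupled with $A$ over $(Y,X)$ so that they differ at each $g$ with probability less than $\epsilon$.
\item[(II)] $x_e$ is $\epsilon$-determined by $(Y^+,\hat A)$.
\item[(III)] $\hat A_e$ is $\epsilon$-determined by $(Y^+,x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N$ bound the size of the blocks. We choose parameters in the following order:
\begin{itemize}
\item By Lemma \ref{lem:strong}, choose $F \Subset G$ containing $e$ and an integer $M_0$ so that $x_e$ is $\epsilon/2$-determined by $Y$, $\tau$ and $(A_g,\lfloor M_0\xi_g \rfloor)_{g \in F}$.
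\item Choose $\gamma \in (0,1)$ with $|F|(\gamma+\sqrt{N\gamma})<\epsilon/2$.
\item Choose a finite probability vector $\alpha'$ so that $H_0:=H(\alpha \times \alpha')$ is positive and $h-\gamma<H_0<h$.
\item Choose a multiple $M$ of $M_0$ with $M^{-1}\log 2<h-H_0$.
\item Choose a dyadic $t^*$ so that $\eta:=(H_0-h(t^*))/3$ is positive and
\begin{equation}\label{eq:eta}
h-h(t^*)<\gamma, \qquad M^{-1}\log 2+4\eta<h-H_0.
\end{equation}
\end{itemize}
Call $g$ \emph{early} if $t_g<t^*$ and \emph{late} otherwise. After refining the schedule, the set of early elements is a factor of the transcript, which we still denote by $Y$.

\medskip\noindent\emph{An enlarged output.}
Let $A'$ have law $(\alpha')^G$ and be independent of everything else. Put $\Theta=((A,A'),\lfloor M\xi \rfloor)$, an i.i.d.\ process. For a block $b$, a value $\theta=(a,w)$ of $\Theta|_b$ and a possible list $\lambda$, put
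$$\Lambda_b(\lambda,\theta)=\prod_i \frac{r_i[x_i]}{p_i[x_i]}, \qquad r_i=\min\{1,\max\{0,Mq_i-w_{g_i}\}\},$$
where $q_i$ is computed from $\lambda$ and $a$ by \eqref{eq:q}. The average of $r_i$ over $w_{g_i}$ is $q_i$. Hence $\Lambda_b(\lambda,\cdot)$ is a probability density with respect to the law of $\Theta|_b$. These densities satisfy \eqref{eq:split}, and they define a code whose output is $\Theta$. For some constant $R$,
\begin{equation}\label{eq:Lambda}
\Lambda_b \le R \quad\text{and}\quad \Lambda_b(\lambda,\cdot) \le \prod_i p_i[x_i]^{-1}.
\end{equation}
For a finite union $B$ of blocks, let $\Lambda_B$ be the product of the $\Lambda_b$.

Let $\Theta^*=(A^*,W^*)$ be the output of this code when the late entries are ignored. The relative entropy of the conditional law of $\Theta|_b$ with respect to that of $\Theta^*|_b$ is at most the sum of $-\log p_g[x_g]$ over the late $g \in b$. For the block of $e$, this sum has expectation at most $N\gamma$, by \eqref{eq:eta} and mass transport. By Pinsker's inequality we can couple so that
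\begin{equation}\label{eq:star}
\PP(\Theta^*_g \ne \Theta_g) \le \sqrt{N\gamma}.
\end{equation}

\medskip\noindent\emph{Large blocks.}
The orbit relation of $Y$, restricted to the roots of the blocks, contains an ergodic hyperfinite subrelation \cite[Theorem 3.5]{Kechris}. So there is a sequence of coarser and coarser partitions of $G$ into finite unions of blocks, all factors of $Y$, that together generate an ergodic relation. Its classes are infinite, so it remains ergodic on the product of $Y$ with any i.i.d.\ process.

Let $B$ be the class of $e$ in the $n$'th partition, and let $\lambda^*$ be its list of early entries. Limits below are as $n \to \infty$. Call a word $a$ on $B$ \emph{typical} if $\beta^B(a) \le \exp(-(H_0-\eta)|B|)$. We have $|B| \to \infty$. By Lemma \ref{lem:strong} and reverse martingale convergence, with probability tending to one $A^*|_B$ is typical and
\begin{gather}
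\prod_{g \in B \text{ early}} p_g[x_g] \ge \exp(-(H_0-2\eta)|B|), \label{eq:early}\\
\prod_{g \in B \text{ late}} p_g[x_g] \le \exp(-(h-H_0)|B|), \label{eq:late}\\
\beta^B(A^*|_B)\,\Lambda_B(\lambda^*,\Theta^*|_B) \ge \exp(-(M^{-1}\log 2+4\eta)|B|). \label{eq:mass}
\end{gather}
For \eqref{eq:mass} we used two facts. The processes $\Theta^*$ and $\Theta$ have the same joint law with $Y$, $\tau$ and the early values of $x$. Also $\EE(-\log r_e[x_e]) \le M^{-1}\log 2$, because $r_e$ is a conditional probability of $x_e=1$ and lies in $\{0,1\}$ with probability at least $1-1/M$.

\medskip\noindent\emph{The new code.}
Its blocks are the classes $B$. Add noise that supplies, independently for each $B$, a uniform point $u \in \mathbb{R}/\mathbb{Z}$ and independent uniform words $c(a) \in \{0,\ldots,M-1\}^B$, one for each word $a$ on $B$. Put
$$\nu_\lambda(a)=1_{[a \text{ typical}]}\,\beta^B(a)\,\Lambda_B(\lambda,(a,c(a))), \qquad S_\lambda=\sum_a \nu_\lambda(a).$$
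Until the first late entry we use the rule
$$\pi_B(\lambda)=(1-\gamma)\nu_\lambda+\left(1-(1-\gamma)S_\lambda\right)\rho,$$
where $\rho$ is the probability vector for which $\pi_B(\emptyset)=\beta^B$. There is one exception. If, given the next pair $(g,p)$, one of the possible values of $x_g$ would make $(1-\gamma)S>1$, we \emph{freeze} the current vector for the rest of this stage. In either case \eqref{eq:split} holds. Let $\pi^*$ be the vector at the end of the stage.

Divide $\mathbb{R}/\mathbb{Z}$ into consecutive arcs $I_a$ of lengths $\pi^*(a)$, starting from $u$. Put $J=[0,1)$. At each further entry $(g,p,x)$, split $J$ into two intervals in the ratio $p:(1-p)$, and keep the first if $x=1$ and the second otherwise. The rule is $\pi_B(\lambda)(a)=|I_a \cap J|/|J|$, which also satisfies \eqref{eq:split}.

Let $\hat A$ be the output, and put $\hat\Theta|_B=(\hat A|_B,c(\hat A|_B))$. Averaging over $u$ shows that, given $(Y,\tau,X)$ and all the words $c(a)$, the words $\hat A|_B$ are independent with laws $\pi^*$.

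\medskip\noindent\textbf{Claim A:} The probability that $B$ freezes tends to zero.

\noindent\textbf{Proof of Claim A:}
Condition on $(Y,\tau,X)$ and assume \eqref{eq:early}. Only $2|B|$ lists matter: the initial segments of $\lambda^*$, with the last value of $x$ possibly changed. For each of them $\Lambda_B \le R\exp((H_0-2\eta)|B|)$, by \eqref{eq:Lambda}. The terms of $S_\lambda$ are independent. So $\EE S_\lambda \le 1$ and
$$\mathit{Var}(S_\lambda) \le \exp(-(H_0-\eta)|B|)\cdot\max\Lambda_B \le R\exp(-\eta|B|).$$
Now apply Chebyshev's inequality.

\medskip\noindent\textbf{Claim B:} There is a coupling over $(Y,\tau,X)$ with $\PP(\hat\Theta|_B \ne \Theta^*|_B) \le \gamma+o(1)$.

\noindent\textbf{Proof of Claim B:}
Condition on $(Y,\tau,X)$. For typical $a$,
$$\EE\left(\nu_{\lambda^*}(a)\,;\,c(a)=w\right)=\PP(\Theta^*|_B=(a,w)).$$
So the laws of both $\hat\Theta|_B$ and $\Theta^*|_B$ dominate the measure
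$$(a,w) \mapsto (1-\gamma)\,\EE\left(\nu_{\lambda^*}(a)\,;\,c(a)=w,\ B \text{ does not freeze}\right).$$
Its total mass tends to $1-\gamma$ in probability, by Claim A, the variance bound, and the typicality of $A^*|_B$. Both processes are conditionally independent over the classes, so we can couple them class by class.

\medskip\noindent\textbf{Claim C:} With probability at least $1-\gamma-o(1)$, the final interval $J$ lies in a single arc.

\noindent\textbf{Proof of Claim C:}
Averaging over $u$, the probability that $J \subset I_a$ is at least $\pi^*(a)-|J|$. So the probability of failure is at most
$$\EE\sum_a \min\{\pi^*(a),|J|\}=\EE\min\left\{1,\ |J|/\pi^*(\hat A|_B)\right\}.$$
The length $|J|$ is the product in \eqref{eq:late}. By Claims A and B, outside an event of probability $\gamma+o(1)$, the number $\pi^*(\hat A|_B)$ is at least $1-\gamma$ times the left hand side of \eqref{eq:mass}. The ratio then tends to zero by \eqref{eq:eta}.

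\medskip
Fix a large $n$. By \eqref{eq:star} and Claim B, we have $\PP(\hat\Theta_g \ne \Theta_g)<\epsilon/(2|F|)$. This gives (I). Since $\hat\Theta$ is a factor of $(Y^+,\hat A)$, it also shows that $x_e$ is $\epsilon$-determined by $Y^+$, $\tau$ and finitely many letters of $\hat A$. By Claim C, $\hat A_e$ is $\epsilon$-determined by $(Y^+,\tau,x)$. These strict inequalities survive a sufficiently accurate application of Lemma \ref{lem:regular}. Finally, finitely many digits of $\tau$ suffice in the last two statements, so refining the schedule gives (II) and (III).
\end{proof}

\subsection{Complements}

Call a process \textbf{coded} over $Y$ if it is obtained, by applying a map $\Al \to \CC$ to each letter, from the output of a regular code in which either $H(\alpha)<h$ or $|\Al|=1$.

\begin{defn}
A \textbf{complement} for the round is a $\CC$-valued i.i.d.\ process $A$, independent of $Y$, so that $\sigma(Y,A)=\sigma(Y,x)$ modulo null sets, and so that $(Y,X,A^k) \Rightarrow (Y,X,A)$ for some processes $A^k$ coded over $Y$.
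\end{defn}

A complement remains a complement when noise is added.

\begin{lemma}\label{lem:complement}
Let $A^0$ be coded over $Y$. After adding noise, the round has a complement $A$ for which the law of $(Y,X,A)$ is as close as we wish to that of $(Y,X,A^0)$.
\end{lemma}
\begin{proof}
Suppose first that $h=0$. Then $A^0$ is constant and $q_g \in \{0,1\}$, so $(\tau,\xi)$ is independent of $(Y,X)$. By Lemma \ref{lem:strong}, $x$ is a factor of $Y$, and we take $A=A^0$.

Otherwise $H(\alpha)<h$. Apply Lemma \ref{lem:compress} repeatedly, with parameters $\epsilon_1,\epsilon_2,\ldots$. We get outputs $A^k$ with alphabets $\Al_0 \times \cdots \times \Al_k$. Let $Y^\infty$ be $Y$ with all the added noise. Pad the $A^k$ with constants, and let $(Y^\infty,X,A)$ be a limit point in law of $(Y^\infty,X,A^k)$. Then $A$ is i.i.d.\ and independent of $Y^\infty$.

Conclusions (II) and (III) at stage $k$ involve finitely many letters of $A^k$. Choose the later parameters small enough in terms of this number. By (I) and (F2), both conclusions then hold for the first $k+1$ components of $A$, with $2\epsilon_k$ in place of $\epsilon_k$. So $\sigma(Y^\infty,A)=\sigma(Y^\infty,x)$.

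By (I), the initial component of $A$ is close to the original output. It remains to embed $\prod_k \Al_k$ continuously in $\CC$, by a map uniformly close to the given map on $\Al_0$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $A$ be a complement for the round $(v,D)$ over $Y$, and let $Z$ be a factor of $Y$ with $\sigma(Z)=\sigma(Y)$. Suppose $Z_n$ are factors of transcripts $Y_n=(U_n,\omega_n)$, and $(Z_n,\omega_n,X) \Rightarrow (Z,\omega,X)$. Then, after adding noise, there are rounds $(v,D_n)$ over $Y_n$ with complements $A_n$ so that
$$(Z_n,\omega_n,D_n,X,A_n) \Rightarrow (Z,\omega,D,X,A).$$
\end{lemma}
\begin{proof}
By Lemma \ref{lem:complement} and a diagonal argument, it is enough to prove this for coded processes in place of complements. So let $A$ come from a regular code, described by the factor $\kappa$.

By (F1), there are factors $(D_n,\kappa_n)$ of $Z_n$ that converge jointly to $(D,\kappa)$. Read the schedule from $\kappa_n$. Accept a block if $\kappa_n$ describes this same block and the same rule at all of its elements. Make the remaining elements singletons with the constant rule. This is a regular code over $Y_n$, and $e$ lies in an accepted block with probability tending to one.

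Adjoin the variables $\tau$. The pattern $\omega_{t_g}$ is an almost surely continuous function of $(\omega,D,s,\tau,X)$. So Lemma \ref{lem:continuity}(b) applies to the explorations stopped at time $t_g$, and the numbers $p_g$ converge jointly with all the other data. The rules are continuous, so the outputs converge. The capacities converge too, so the inequality $H(\alpha)<h$ persists for large $n$.
\end{proof}

\section{Extracting noise from a sparse sample}\label{sec:noise}

Call a $\CC$-valued process \textbf{uniform} if all of its digits are independent fair bits. We first record the argument of Ab\'ert and Weiss.

\begin{lemma}\label{lem:AW}
Let $\kappa^n$ be finite-valued processes with $\PP(\kappa^n_e=\kappa^n_g) \to 0$ for all $g \ne e$. There are maps $\phi_n$ into $\CC$ so that $(\phi_n(\kappa^n_g))_g$ converges in law to the uniform process.
\end{lemma}
\begin{proof}
By Jensen's inequality, for every $F \Subset G$,
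$$\sum_c \PP(\kappa^n_e=c)^2 \le |F|^{-2}\sum_{g,g' \in F}\PP(\kappa^n_g=\kappa^n_{g'}) \to |F|^{-1}.$$
So the left hand side tends to zero. Hence, with probability tending to one, two independent copies of $\kappa^n|_F$ show $2|F|$ distinct values. Choose the values of $\phi_n$ independently and uniformly. For a continuous function on $\CC^F$, its integral against the law of $\phi_n(\kappa^n)$ then has asymptotically the correct mean, and variance tending to zero.
\end{proof}

For $K \Subset G$ put $\name_K(g)=(X_{gk})_{k \in K}$.

\begin{lemma}\label{lem:names}
There are $\theta<1$ and $C$ so that for every $L \ge 1$ there is $K \Subset G$ with $|K| \le CL$ and
$$\PP(\name_K(g)=\name_K(g')) \le 2\theta^L \quad \forall g \ne g'.$$
\end{lemma}
\begin{proof}
By mixing, $\PP(X_e \ne X_g)$ is bounded away from zero outside a finite set of $g$'s. For each remaining $g \ne e$, faithfulness gives $k$ with $\PP(X_k \ne X_{gk})>0$. So there are $K_0 \Subset G$ and $c>0$ with $\PP(\name_{K_0}(g) \ne \name_{K_0}(g')) \ge 2c$ for all $g \ne g'$.

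Lemma \ref{lem:strong}, applied with trivial codes to the rounds $(v_1,G),\ldots,(v_r,G)$, shows that $X$ is a factor of an i.i.d.\ process. So for $\delta<c/2$ there is $F \Subset G$ so that $\name_{K_0}(g)$ is $\delta$-determined by the i.i.d.\ labels in $gF$.

Choose $k_1,\ldots,k_L$ so that the sets $k_iFF^{-1}$ are disjoint, and put $K=\bigcup_i k_iK_0$. Each of the sets $gk_iF \cup g'k_iF$ meets at most two others, so at least $L/3$ of them are pairwise disjoint. The probability in question is thus at most $(1-c)^{L/3}+2L\delta$, and $\delta$ is arbitrary.
\end{proof}

\begin{lemma}\label{lem:noise}
There are transcripts $Y_n=(U_n,\omega_n)$ with $\PP(v \in \dom(\omega_n)) \to 0$ for all $v$, factors $\tilde U^n$ of $Y_n$, and factors $\bar U^n$ of $X$, so that $\tilde U^n$ converges in law to the uniform process and $\PP(\tilde U^n_e \ne \bar U^n_e) \to 0$.
\end{lemma}
\begin{proof}
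\emph{Step 1: Coalescing paths.}
Choose $S \Subset G$ of size $d=n^7$, and let $K$ be given by Lemma \ref{lem:names} with $L=\lceil n^{1/4} \rceil$. For a map $\psi$ from names to $S$ put $f(g)=g\,\psi(\name_K(g))$, and let
$$N_g=\left|\left\{ u \in G ~:~ g \in \{u,f(u),\ldots,f^{n^3}(u)\} \right\}\right|.$$
We claim that $\psi$ can be chosen so that, for large $n$,
\begin{equation}\label{eq:basin}
\EE N_e \ge n^3/2, \qquad \PP(N_e \ge n)=O(n^{-1/2}).
\end{equation}

First suppose that the jumps $g^{-1}f(g)$ are i.i.d.\ uniform on $S$. The path of length $n^3$ from $e$ intersects itself with probability $O(n^6/d)=O(1/n)$. Next search backwards from $e$, looking for the preimages of one discovered point at a time, until $n$ points have been discovered or the search dies out. Given the past, the number of new points at each step is dominated by the binomial law with parameters $d$ and $1/(d-n)$. This law is within $O(n/d)$ of the Poisson law of mean one in total variation. A critical Poisson branching process has at least $n$ individuals with probability $O(n^{-1/2})$. So $\PP(N_e \ge n)=O(n^{-1/2}+n^2/d)$.

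Each of these two procedures inspects $f$ on at most $n^8$ points. Run them with i.i.d.\ jumps independent of $X$. As long as the inspected points have distinct names, this simulates the run in which $\psi$ is uniformly random. Names collide with probability $O(n^{16}\theta^L)$. So for some $\psi$, the probability that the path intersects itself and the probability that $N_e \ge n$ are both $O(n^{-1/2})$. By mass transport, $\EE N_e$ is the expected number of points on the path from $e$. This proves \eqref{eq:basin}.

\emph{Step 2: Sampling.}
Let the noise select each $g \in G$ independently with probability $n^{-2}$. Follow the paths of length $n^3$ from the selected points, revealing the names on the way. This takes finitely many rounds. Let $\hat N_g$ be the number of these paths that visit $g$. It is a factor of the transcript, and
$$\PP(\hat N_e>0) \le \PP(N_e \ge n)+n \cdot n^{-2}=O(n^{-1/2}).$$
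So each site is revealed with probability $O(|K|n^{-1/2})=O(n^{-1/4})$.

Given $X$, the variable $\hat N_e$ is binomial, so
$$\EE|n^2\hat N_e-N_e| \le n\sqrt{\EE N_e} \le \sqrt{2/n}\;\EE N_e.$$
Write the first and last expectations as integrals over level sets. We find $t>0$ so that the sets $M=\{g : N_g>t\}$ and $\hat M=\{g : n^2\hat N_g>t\}$ satisfy
\begin{equation}\label{eq:M}
\delta:=\PP(e \in M)>0, \qquad \PP(e \in M \triangle \hat M) \le \sqrt{2/n}\;\delta.
\end{equation}
Since $\hat N_g>0$ on $\hat M$, we have $\delta=O(n^{-1/2})$. Note that $M$ is a factor of $X$ alone.

\emph{Step 3: Spreading the information.}
Put $k=\lceil n^{1/4}/\delta \rceil=O(\delta^{-3/2})$. By mixing and Chebyshev's inequality, there are $g_1,\ldots,g_k \in G$ so that $M$ misses all of them with probability $O(1/(k\delta))=o(1)$. Let $K'$ be given by Lemma \ref{lem:names} with $L'=\lceil \delta^{-1/2} \rceil$. Put
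$$\kappa_g=(i,\name_{K'}(gg_i)),$$
where $i$ is the least index with $gg_i \in M$, and $\kappa_g=0$ if there is none. For $g \ne e$,
$$\PP(\kappa_e=\kappa_g) \le o(1)+2k\theta^{L'} \to 0.$$

Define $\hat\kappa$ in the same way from $\hat M$. It becomes a factor of the transcript once we reveal $X_g$ for $g \in \hat MK'$, a set of density $O(\sqrt{\delta})$. By \eqref{eq:M}, $\PP(\kappa_e \ne \hat\kappa_e) \le k\delta\sqrt{2/n} \to 0$. Take $\bar U^n=\phi_n(\kappa)$ and $\tilde U^n=\phi_n(\hat\kappa)$, with $\phi_n$ from Lemma \ref{lem:AW}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

A \textbf{coded exploration} is an exploration together with complements $A^1,\ldots,A^k$ for its rounds. By Lemma \ref{lem:complement}, starting from trivial codes, every exploration can be coded after adding noise. The process $A=(A^1,\ldots,A^k)$ is i.i.d.\ and independent of the noise $U$, because each $A^j$ is independent of the preceding transcript.

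The exploration is \textbf{complete} if it reveals all of $X$. In that case
\begin{equation}\label{eq:complete}
\sigma(U,A)=\sigma(U,X).
\end{equation}
Any coded exploration can be completed by appending $r$ rounds. The next lemma shows that $U$ can be approximately removed from either side of \eqref{eq:complete}.

\begin{lemma}\label{lem:backforth}
Let $A=(A^1,\ldots,A^k)$ be the complements of a complete coded exploration. Let $\epsilon>0$, and let $\varphi$ be a continuous finite-valued function on $\CC^k$. For each of the two conditions below, there is a complete coded exploration that satisfies it, whose complements can be listed as $\hat A=(\hat A^1,\ldots,\hat A^l)$ with $l \ge k$, so that $(X,\hat A^1,\ldots,\hat A^k)$ is as close in law as we wish to $(X,A)$.
\begin{enumerate}
\item[(a)] $X_e$ is $\epsilon$-determined by $\hat A$.
\item[(b)] $\varphi(\hat A^1_e,\ldots,\hat A^k_e)$ is $\epsilon$-determined by $X$.
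\end{enumerate}
\end{lemma}
\begin{proof}
Relabeling, we can assume that the noise $U$ is the uniform process. Suppose we have coded explorations with transcripts $Y_n=(U_n,\omega_n)$, where $\PP(v \in \dom(\omega_n)) \to 0$ for all $v$, and factors $\tilde U^n$ of $Y_n$ with $\tilde U^n \Rightarrow U$. By Lemma \ref{lem:continuity}(a),
$$(\tilde U^n,\omega_n,X) \Rightarrow (U,\omega^0,X).$$

Apply Lemma \ref{lem:transfer} to the $k$ given rounds in turn, with $Z=(U,\omega^{j-1},A^1,\ldots,A^{j-1})$ in the $j$'th round. The pattern after a round is a continuous function of $(\omega,D,X)$, so the hypothesis of the lemma is maintained. This extends the $n$'th exploration by $k$ rounds, whose complements $A_n=(A^1_n,\ldots,A^k_n)$ satisfy
$$(\tilde U^n,X,A_n) \Rightarrow (U,X,A).$$
Complete the exploration, and list the complements $A_n$ first.

By \eqref{eq:complete}, $X_e$ agrees with a continuous finite-valued function of $(U,A)$ with probability greater than $1-\epsilon/2$. The same holds for $\varphi(A_e)$ and $(U,X)$. So for large $n$:
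\begin{itemize}
\item $X_e$ is $\epsilon/2$-determined by $(\tilde U^n,A_n)$.
\item $\varphi((A_n)_e)$ is $\epsilon/2$-determined by $(\tilde U^n,X)$.
\end{itemize}
Both statements involve only a fixed finite set of coordinates. It remains to choose $Y_n$ and $\tilde U^n$.

For (a), take $v$ so that $X(v)$ is not constant. Use a single round $(v,D)$, where the noise places each $g$ in $D$ independently with probability $1/n$. Its complement is a non-constant i.i.d.\ process, and so it is free. By Lemma \ref{lem:AW}, applied to finitely many of its digits on larger and larger windows, we can take $\tilde U^n$ to be a factor of this complement. Then $(\tilde U^n,A_n)$ is a function of $\hat A$.

For (b), code the explorations of Lemma \ref{lem:noise}. On any fixed finite set, $\tilde U^n$ agrees with the factor $\bar U^n$ of $X$ with probability tending to one.
\end{proof}

To conclude the proof of Theorem \ref{thm:main}, start with any complete coded exploration. Apply Lemma \ref{lem:backforth} repeatedly, alternating between (a) and (b). At the $n$'th stage take $\epsilon=1/n$, and let $\varphi$ record the first $n$ digits of each of the existing complements. Padding with constants, we get a sequence of joint laws of $X$ and an i.i.d.\ process with values in $\CC^{\mathbb{N}}$.

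The conclusion of each stage says that a certain clopen set, which involves only $X$ and the complements already constructed, has measure greater than $1-1/n$. Make each stage accurate enough to preserve these finitely many strict inequalities from the earlier stages.

Let $(X,A)$ be a limit point in law. Then $A$ is i.i.d., and the $n$'th clopen set has measure at least $1-1/n$. So $X_e$ is almost surely a function of $A$, and every digit of $A_e$ is almost surely a function of $X$. By invariance, the joint law is carried by the graph of an isomorphism. \qed

\section{Determinantal processes and completely positive entropy}

We now verify the criterion. In this section we also allow $G$ to act on $\ell^2(V)$ with signs, $g\delta_v=\pm\delta_{gv}$.

\begin{lemma}\label{lem:det}
If $Q$ is a positive contraction that commutes with $G$, then $\mu_Q$ is Lipschitz predictable.
\end{lemma}
\begin{proof}
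We use the following facts from \cite[Sections 6--8]{Lyons}. For $S \subset V$ write $[S]=\ell^2(S)$, and let $P_{\mathcal{W}}$ be the projection onto a closed subspace $\mathcal{W}$.
\begin{itemize}
\item Every $\mu_Q$ has trivial tail, and conditioning it on a finite feasible pattern gives a measure of the same kind.
\item Suppose $Q=P_{\mathcal{H}}$, and a finite feasible pattern has ones on $S_1$ and zeros on $S_0$. For $v \notin S_0 \cup S_1$, the conditional probability that $x(v)=1$ is $\|P_{\mathcal{W}}\delta_v\|^2$, where
$$\mathcal{W}=(\mathcal{H} \cap [S_1]^\perp)+[S_0]=(\mathcal{H}+[S_0]) \cap [S_1]^\perp.$$
\end{itemize}

The positive contractions are compact in the weak operator topology, so the measures $\mu_Q$ form a closed set. This gives (P3).

For (P1) and (P2) we can assume $Q=P_{\mathcal{H}}$. Indeed, $Q$ is a corner of the equivariant projection
$$\begin{pmatrix} Q & \sqrt{Q-Q^2} \\ \sqrt{Q-Q^2} & I-Q \end{pmatrix}$$
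on $\ell^2(V \sqcup V)$, and we can use patterns that are blank on the second copy of $V$.

For an arbitrary pattern $\omega$, with ones on $S_1$ and zeros on $S_0$, put
$$\mathcal{W}(\omega)=\overline{(\mathcal{H} \cap [S_1]^\perp)+[S_0]}, \qquad \mathcal{W}'(\omega)=\overline{\mathcal{H}+[S_0]} \cap [S_1]^\perp.$$
Define $\Phi_v(\omega)=\omega(v)$ for $v \in \dom(\omega)$, and $\Phi_v(\omega)=\|P_{\mathcal{W}(\omega)}\delta_v\|^2$ otherwise.

Over any probability preserving action of $G$, the bounded equivariant random operators on $\ell^2(V)$ form a finite von Neumann algebra, with faithful trace
$$\mathit{tr}(T)=\sum_{j \le r}|\mathit{stab}(v_j)|^{-1}\,\EE\langle T\delta_{v_j},\delta_{v_j}\rangle.$$
The projection lattice of a finite von Neumann algebra is modular, and $[S_0] \subset [S_1]^\perp$. So $\mathcal{W}(\omega)=\mathcal{W}'(\omega)$ almost surely for every invariant random pattern.

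For $F \Subset V$, the subspace associated with $\omega|_F$ lies between
$$(\mathcal{H} \cap [S_1]^\perp)+[S_0 \cap F] \quad\text{and}\quad \overline{\mathcal{H}+[S_0]} \cap [S_1 \cap F]^\perp.$$
As $F$ grows, the first increases to $\mathcal{W}(\omega)$ and the second decreases to $\mathcal{W}'(\omega)$. This proves (P1).

Finally, let $\omega,\omega'$ be jointly invariant, and let $\Delta$ be the set where they differ. Let $\omega^-$ and $\omega^+$ be obtained from $\omega$ by filling $\Delta$ with ones and with zeros, respectively. Both $\mathcal{W}(\omega)$ and $\mathcal{W}(\omega')$ lie between $\mathcal{W}(\omega^-)$ and $\mathcal{W}(\omega^+)$. Intersecting a subspace with $[\Delta]^\perp$, or adding $[\Delta]$ to it, changes the trace of its projection by at most $\mathit{tr}(P_{[\Delta]})$. Hence
$$\mathit{tr}\left(P_{\mathcal{W}(\omega^+)}-P_{\mathcal{W}(\omega^-)}\right) \le 2\,\mathit{tr}(P_{[\Delta]}).$$
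For $v \notin \Delta$, the diagonal entry at $v$ of the operator on the left bounds $|\Phi_v(\omega)-\Phi_v(\omega')|$. This proves (P2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
The first claim follows from Lemma \ref{lem:det} and Theorem \ref{thm:main}. Distinct sites have non-positive covariance under $\mu_Q$. So an element of $G$ that acts trivially must fix every $v$ with $0<Q(v,v)<1$. If $V=G$ and $Q \ne 0,I$, then every site has this property, so the action is faithful.
\end{proof}

We conclude with two corollaries.

\begin{cor}
Consider a locally finite simple Cayley graph of an infinite group $G$ that is not a tree. The action of $G$ on its free uniform spanning forest is isomorphic to a Bernoulli shift.
\end{cor}
\begin{proof}
Let $V$ be the set of edges, and identify $\ell^2(V)$ with the square-summable antisymmetric functions on oriented edges. The forest has law $\mu_Q$, where $Q$ is the projection onto the orthogonal complement of the finite cycles \cite{BLPS}. Every edge $v$ of a cycle has $0<Q(v,v)<1$. An element that fixes two adjacent edges fixes their common vertex, and so it is trivial. Thus the action is faithful, and Lemma \ref{lem:det} and Theorem \ref{thm:main} apply.
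\end{proof}

Recall that an action has \textbf{completely positive $\Sigma$-entropy}, for a sofic approximation $\Sigma$, when each of its non-trivial factors has positive $\Sigma$-entropy.

\begin{cor}
Let $G$ be an infinite countable sofic group with a sofic approximation $\Sigma$. Every faithful action $G \curvearrowright (\{0,1\}^V,\mu_Q)$ as in Theorem \ref{thm:det} has completely positive $\Sigma$-entropy. Two such actions are isomorphic if and only if they have the same $\Sigma$-entropy.
\end{cor}
\begin{proof}
Non-trivial Bernoulli shifts have completely positive $\Sigma$-entropy \cite{Kerr}. Their $\Sigma$-entropy is the Shannon entropy of the base \cite{Bowen,KerrLi}, and bases of equal entropy give isomorphic shifts \cite{SewardIso}. Now apply Theorem \ref{thm:det}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} M. Ab\'ert and B. Weiss. Bernoulli actions are weakly contained in any free action. \emph{Ergodic Theory Dynam. Systems}, 33, 2013.

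\bibitem{BLPS} I. Benjamini, R. Lyons, Y. Peres, and O. Schramm. Uniform spanning forests. \emph{Ann. Probab.}, 29, 2001.

\bibitem{BSW} I. Benjamini, O. Schramm, and D. B. Wilson. Balanced Boolean functions that can be evaluated so that every input bit is unlikely to be read. In \emph{Proc. 37th ACM Symposium on Theory of Computing}, 2005.

\bibitem{Bowen} L. Bowen. Measure conjugacy invariants for actions of countable sofic groups. \emph{J. Amer. Math. Soc.}, 23, 2010.

\bibitem{BR} R. Burton and A. Rothstein. Isomorphism theorems in ergodic theory. Technical report, Oregon State University, 1977.

\bibitem{HanHoshi} T. S. Han and M. Hoshi. Interval algorithm for random number generation. \emph{IEEE Trans. Inform. Theory}, 43, 1997.

\bibitem{Hayes} B. Hayes. Polish models and sofic entropy. arXiv:1411.1510.

\bibitem{Kechris} A. S. Kechris. \emph{Global aspects of ergodic group actions}. Amer. Math. Soc., 2010.

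\bibitem{Kerr} D. Kerr. Bernoulli actions of sofic groups have completely positive entropy. \emph{Israel J. Math.}, 202, 2014.

\bibitem{KerrLi} D. Kerr and H. Li. Bernoulli actions and infinite entropy. \emph{Groups Geom. Dyn.}, 5, 2011.

\bibitem{Kieffer} J. C. Kieffer. A generalized Shannon--McMillan theorem for the action of an amenable group on a probability space. \emph{Ann. Probab.}, 3, 1975.

\bibitem{LindSchmidt} D. Lind and K. Schmidt. New examples of Bernoulli algebraic actions. \emph{Ergodic Theory Dynam. Systems}, 42, 2022.

\bibitem{Lyons} R. Lyons. Determinantal probability measures. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 98, 2003.

\bibitem{LyonsSteif} R. Lyons and J. E. Steif. Stationary determinantal processes: phase multiplicity, Bernoullicity, entropy, and domination. \emph{Duke Math. J.}, 120, 2003.

\bibitem{LyonsThom} R. Lyons and A. Thom. Invariant coupling of determinantal measures on sofic groups. \emph{Ergodic Theory Dynam. Systems}, 36, 2016.

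\bibitem{MRV} N. Meesschaert, S. Raum, and S. Vaes. Stable orbit equivalence of Bernoulli actions of free groups and isomorphism of some of their factor actions. \emph{Expo. Math.}, 31, 2013.

\bibitem{Meszaros} A. M\'esz\'aros. Limiting entropy of determinantal processes. \emph{Ann. Probab.}, 48, 2020.

\bibitem{Mey} T. Meyerovitch. Positive sofic entropy implies finite stabilizer. arXiv:1504.08137.

\bibitem{NSZ} D. Nam, A. Sly, and L. Zhang. Ising model on trees and factors of IID. \emph{Comm. Math. Phys.}, 389, 2022.

\bibitem{OW} D. S. Ornstein and B. Weiss. Entropy and isomorphism theorems for actions of amenable groups. \emph{J. Analyse Math.}, 48, 1987.

\bibitem{Popa} S. Popa. Some computations of 1-cohomology groups and construction of non-orbit-equivalent actions. \emph{J. Inst. Math. Jussieu}, 5, 2006.

\bibitem{SewardSinai} B. Seward. Positive entropy actions of countable groups factor onto Bernoulli shifts. \emph{J. Amer. Math. Soc.}, 33, 2020.

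\bibitem{SewardIso} B. Seward. Bernoulli shifts with bases of equal entropy are isomorphic. \emph{J. Mod. Dyn.}, 18, 2022.

\bibitem{Wyner} A. D. Wyner. The common information of two dependent random variables. \emph{IEEE Trans. Inform. Theory}, 21, 1975.

\end{thebibliography}
\end{document}
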